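\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\frag}{\operatorname{frag}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\overline{\partial}}

\begin{document}
\title[Real analytic diffeomorphisms of open manifolds]{Normal subgroups and commutator length for real analytic diffeomorphisms of open manifolds}
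\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S05, 58D05. Secondary 20E32, 32C05, 32W05.}
\keywords{Real analytic diffeomorphisms; Open manifolds; Uniform perfectness; Cousin problem}

\begin{abstract}
We reduce the description of normal subgroups and, up to an additive constant, of commutator length in the real analytic diffeomorphism group of any connected manifold to the smooth case. In particular, the identity component is simple for the interior of a compact manifold with boundary, and uniformly simple for $\R^n$.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a group and let $g\in G$ be non-trivial. Which elements of $G$ are products of conjugates of $g^{\pm1}$, and how many factors do they require? We consider this question for the group $\Diff^\omega(M)_0$ of real analytic diffeomorphisms of a connected $n$-manifold $M$ that are smoothly isotopic to the identity.

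Much is known about the smooth group $\Diff^\infty(M)_0$. For closed $M$ it is simple \cite{Thurston}, and the number of factors is bounded if $n\neq2,4$ \cite{BIP,Ts09,Ts12}. For open $M$ it is never simple, because the compactly supported elements form a normal subgroup. We refer to \cite{McDuff} for its normal subgroups and to \cite{FRY} for commutator length. These results rest on partitions of unity. In the analytic category, Herman \cite{Herman} proved simplicity for tori, and Tsuboi \cite{TsAn} proved perfectness for closed manifolds with suitable circle actions. We know of no published treatment of general open manifolds, nor of uniform bounds on general closed ones.

Our goal is to treat both problems. Call a smooth diffeomorphism elementary if it is isotopic to the identity inside a locally finite disjoint union of balls. Let $\F$ be the group generated by the elementary diffeomorphisms and let $\frag$ be the associated word length. We prove (Theorem \ref{main}) that, for \emph{every} connected $M$ and every analytic diffeomorphism $g\ne\id$, each analytic $f\in\F$ is a product of at most
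$$
8\frag(f)+C(n)
$$
analytic conjugates of $g^{\pm1}$. It follows that the non-trivial normal subgroups of $\Diff^\omega(M)_0$ correspond bijectively to the normal subgroups of $\Diff^\infty(M)_0$ that are open in the fine topology. If $M$ is the interior of a compact manifold with boundary, then $\Diff^\omega(M)_0$ is simple, unlike its smooth counterpart. It also follows that the analytic and smooth commutator lengths differ by at most $C(n)$, so that every uniform perfectness theorem for $\Diff^\infty(M)_0$ holds for $\Diff^\omega(M)_0$. Closed manifolds are allowed throughout. For them the theorem contains the extension of Herman's result to all manifolds, and it gives uniform simplicity for spheres and in all dimensions other than $2$ and $4$.

Debrouwere and Vindas \cite{DV} study the first Cousin problem for classes without partitions of unity. They split functions near compact sets and then deal with the passage to open sets as a separate problem. We consider a Cousin problem for composition in place of addition. A Cousin splitting distributes the complex singularities of a diffeomorphism among several factors, and conjugation moves these singularities away from $M$. This only works if the diffeomorphism moves points by much less than its radius of analyticity. On an open manifold that radius can decay arbitrarily fast, and the linear $\operatorname{Proj}^1$-argument of \cite{DV} is not available. We therefore first factor into diffeomorphisms that fix a sequence of compact hypersurfaces. There are arbitrarily thin complex neighborhoods of $M$ that are almost invariant under such maps, and on them we solve the Cousin problem with bounds that depend only on $n$.

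The article is organized as follows. Section \ref{sect-prelim} recalls some facts on diffeomorphism groups. Diffeomorphisms that fix hypersurfaces are studied in Section \ref{sect-walls}. Section \ref{sect-tubes} deals with approximation on tubes of variable width, and Section \ref{sect-Cousin} with the linear and non-linear Cousin problems on them. The main theorem and its consequences are proved in Section \ref{sect-normal}.

Several of our tools are adapted from earlier work. The non-linear splitting is a version of a lemma of Forstneri\v c \cite[Thm.\ 4.1]{Forstneric}, and we apply it in the manner of Grauert's bump method \cite{Grauert}. The use of the Schauder--Tychonoff theorem goes back to Mather \cite{Mather}. Factorizations into analytic maps tangent to the identity along analytic sets were used by Tsuboi \cite{TsAn}.

\section{Diffeomorphism groups and the fine topology}\label{sect-prelim}
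Throughout, $M$ is a connected, second countable real analytic manifold without boundary, of dimension $n\geq1$. We realize it as a closed analytic submanifold of $\R^m$, $m=2n+1$ \cite{Grauert}. We write $\pi$ for the nearest point projection onto $M$, which is analytic near $M$. The first Cousin problem for analytic functions on $M$ is solvable \cite{Cartan,Grauert}. Unless further parameters are indicated, $c$ and $C$ denote positive constants that depend \emph{only on $n$} and may change from line to line. We set $[a,b]=aba^{-1}b^{-1}$.

We give $\Diff^\infty(M)$ the \emph{fine topology}, that is, the strong $C^1$-topology. It is a topological group, it is open in $C^\infty(M,M)$, and $\Diff^\omega(M)$ is dense in it (see \cite[Chap.\ 2]{Hirsch}).

A \emph{family of cells} is a locally finite family $(O_\alpha)$ of disjoint, relatively compact open subsets of $M$, each diffeomorphic to $\R^n$. A smooth diffeomorphism is \emph{elementary} for this family if it is the identity outside $\bigcup O_\alpha$ and restricts on each $O_\alpha$ to an element of $\Diff_c^\infty(O_\alpha)_0$, the group of end points of compactly supported isotopies. The elementary diffeomorphisms, for all families of cells, generate a normal subgroup $\F$ of $\Diff^\infty(M)$, contained in $\Diff^\infty(M)_0$. For $f\in\F$, let $\frag(f)$ be the least number of elementary factors of $f$. We set
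$$
\F^\omega=\F\cap\Diff^\omega(M).
$$
The next two lemmas are standard (cf.\ \cite{BIP,Ts09}).

\begin{lemma}\label{fragmentation}
Let $S\subset M$ be a closed smooth hypersurface, possibly empty. There is an open neighborhood $\mathcal U_S$ of $\id$ such that each $f\in\mathcal U_S$ is a product of $n+1$ elementary diffeomorphisms. If $f=\id$ near $S$, the cells can be taken disjoint from $S$. In particular, $\F$ is open.
\end{lemma}
\begin{proof}
Thicken the simplices of a triangulation of $(M,S)$, one dimension at a time. This covers $M$ by $n+1$ families of cells, and each cell either misses $S$ or is cut by $S$ into two cells. Let $\chi_0,\dots,\chi_n$ be a partition of unity subordinate to the unions of these families. For $f$ near $\id$, all the maps
$$
f_{i,s}=\pi\circ\big(\id+(\chi_0+\dots+\chi_{i-1}+s\chi_i)(f-\id)\big),\qquad 0\le s\le1,
$$
are diffeomorphisms. The isotopy $f_{i,0}^{-1}f_{i,s}$ is supported in $\supp\chi_i\cap\supp f$, and $f$ is the product of the end points of these isotopies.
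\end{proof}

\begin{lemma}\label{eight}
Let $g\in\Diff^\omega(M)$, $g\neq\id$. If $f$ is elementary for $(O_\alpha)$, then $f$ is a product of eight factors $hg^{\pm1}h^{-1}$ with each $h$ elementary for $(O_\alpha)$.
\end{lemma}
\begin{proof}
The fixed point set of $g$ is nowhere dense. We can thus choose inductively $p_\alpha\in O_\alpha$ such that the closed sets $\{p_\alpha\}$ and $\{g(p_\alpha)\}$ are disjoint. The first one has an open neighborhood $O$ with $g(O)\cap O=\emptyset$. Each element of $\Diff^\infty_c(\R^n)_0$ is a product of two commutators \cite{BIP,Ts08}. Shrinking the supports of their entries, we get $f=k[a,b][a',b']k^{-1}$, where all five maps are elementary for $(O_\alpha)$ and $a,b,a',b'$ are supported in $O$. Finally,
$$
[a,b]=[[a,g],b]=(aga^{-1})\,g^{-1}\,(bgb^{-1})\,(ba\,g^{-1}a^{-1}b^{-1}),
$$
and likewise for $[a',b']$.
\end{proof}

From now on we fix $g\in\Diff^\omega(M)$, $g\ne\id$. For $f\in\F^\omega$, let $|f|_g\in\N\cup\{\infty\}$ be the least number of factors $hg^{\pm1}h^{-1}$, $h\in\F^\omega$, whose product is $f$. This length is symmetric, subadditive, and invariant under conjugation in $\F^\omega$. Approximating the conjugating maps in Lemma \ref{eight} by analytic ones, we obtain:
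\begin{equation}\label{density}
\text{each } h\in\F \text{ lies in the closure of } \{f\in\F^\omega : |f|_g\le8\frag(h)\}.
\end{equation}

\begin{lemma}\label{relative}
Let $\theta$ be an analytic function on $M$ for which $0$ is a regular value. Let $h\in\Diff^\infty(M)$ be analytic near $\Sigma=\theta^{-1}(0)$. Then, every neighborhood of $h$ contains an analytic $h'$ with $h'-h=O(\theta^2)$ along $\Sigma$.
\end{lemma}
\begin{proof}
Let $h$ be analytic on the open set $U\supset\Sigma$. Solving a Cousin problem, write $h/\theta^2=a-b$ on $U\setminus\Sigma$, with $a:M\setminus\Sigma\to\R^m$ and $b:U\to\R^m$ analytic. Then $F=\theta^2a=h+\theta^2b$ is analytic on $M$, and $v=(h-F)/\theta^2$ is smooth. Take $h'=\pi\circ(F+\theta^2v')$, where $v'$ is analytic and finely close to $v$.
\end{proof}

\section{Diffeomorphisms that fix a wall}\label{sect-walls}
Let $R_1\ge2$ and $R_{j+1}\geq R_j+2$, $j\geq1$, be regular values of $|x|$ on $M$. We call the union $S$ of the compact hypersurfaces $S_j=\{x\in M:|x|=R_j\}$ a \emph{wall}. It may be empty. It is the regular zero set of an analytic function $\theta$, namely an entire function of $|x|^2$ with simple zeros at the $R_j^2$. We say that a diffeomorphism \emph{respects} $S$ if it maps each set $\{x\in M:|x|<R_j\}$ onto itself. We put
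$$
d_j(x)=\min\big(1,\max(0,R_j-|x|)\big),\qquad x\in\R^m,
$$
and near $S_j$ we write $t=|x|-R_j$.

\begin{proposition}\label{gammas}
Let $S$ be a wall. There are $\gamma_0,\dots,\gamma_m\in\F^\omega$ fixing $S$ pointwise, with $\gamma_0\ne\id$ and $|\gamma_i|_g\le C$, such that:
\begin{itemize}
\item[$(i)$] $\|d\gamma_i^{\pm1}\|<5/2$ and $d_j\circ\gamma_i^{\pm1}\le3d_j$ on $M$, for all $i$ and $j$.
\item[$(ii)$] $0<(t\circ\gamma_0)/t<0.55$ on each $S_j$, the quotient being extended analytically.
\item[$(iii)$] $\max_i|\gamma_i(x)-x|\ge\min(\dist(x,S)/4,\kappa(x))$ on $M$, for some positive continuous function $\kappa$.
\end{itemize}
\end{proposition}
\begin{proof}
STEP $1$: Let $h\in\F$ fix $S$ pointwise and be analytic near $S$. We show that $h$ can be approximated by $\gamma\in\F^\omega$ that fix $S$ pointwise and satisfy $|\gamma|_g\le8\frag(h)+C$.

There are diffeomorphisms arbitrarily near $\id$ that push $S$ off itself. By Lemma \ref{fragmentation} and \eqref{density}, there is $g_1\in\F^\omega$ with $|g_1|_g\le C$ and $g_1(S)\cap S=\emptyset$. Fix a smooth function $\chi$ equal to $1$ near $S$ and to $0$ near $g_1^{-1}(S)$. Let $k\in\F^\omega$ be close to $h$, with $|k|_g\le8\frag(h)$. We apply Lemma \ref{relative} to $\pi\circ(\id+\chi(k^{-1}h-\id))$ and the function $\theta\cdot(\theta\circ g_1)$. This gives an analytic $a$ close to $\id$, with $a=k^{-1}$ on $S$ and $a=\id$ on $g_1^{-1}(S)$. Then $[a,g_1]=k^{-1}$ on $S$, and we take $\gamma=k[a,g_1]$.

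STEP $2$: Construction of $\gamma_0$. If $S=\emptyset$, we apply the first step to any $h\neq\id$ near $\id$. Otherwise, the gradient lines of $|x|$ give analytic collar coordinates $(y,t)$, $y\in S_j$, near each $S_j$. Take $v\in C_c^\infty(-1,1)$ with $|v'|\le\log2$ and $v(t)=-t\log2$ near $0$. Let $h_0$ be the time one map of the vector field that equals $\lambda_jv(t/\lambda_j)\partial_t$ on the $j$-th collar and vanishes elsewhere. For small $\lambda_j>0$ we have $\|dh_0^{\pm1}\|<5/2$ and $d_j\circ h_0^{\pm1}\le2d_j$. A partition of unity in $y$, subordinate to $n$ families of cells of $S$, splits this field into commuting fields. Hence $\frag(h_0)\le n$.

We let $\gamma_0$ approximate $h_0$ as in the first step. A map $k$ close enough to $\id$ that fixes $S$ satisfies $3|k(x)-x|\le\min(1,\min_j||x|-R_j|)$, and so $2d_j/3\le d_j\circ k\le4d_j/3$. Thus $\gamma_0$ satisfies $(i)$ and $(ii)$. Since $dh_0$ halves the normal vectors of $S$, we also have $|\gamma_0(x)-x|\ge\dist(x,S)/4$ on an open neighborhood $O$ of $S$. If $S=\emptyset$, we put $O=\emptyset$.

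STEP $3$: Let $\beta\ge0$ be a finely small smooth function, zero near $S$ and positive on $M\setminus O$. Let $e_1,\dots,e_m$ be the standard basis of $\R^m$. The maps $h_i(x)=\pi(x+\beta(x)e_i)$ have no common fixed point in the closed set $M\setminus O$. This is an open condition, so we may take for $\gamma_i$ the approximations of $h_i$ given by the first step.
\end{proof}

\begin{proposition}\label{smoothword}
Let $f\in\mathcal U_S$ be analytic, with $f-\id=O(\theta^2)$ along $S$. Then, $f$ is a product of at most $8n+10$ factors $h\gamma_0^{\pm1}h^{-1}$, where each $h\in\F$ respects $S$.
\end{proposition}
\begin{proof}
Write $\gamma=\gamma_0$ and $\beta=\gamma f$. We first conjugate $\beta$ to $\gamma$ near $S_j$ by the classical iteration of Koenigs and Sternberg \cite{Sternberg}. On a small neighborhood of $S_j$ in a complexification of $M$, the map $\gamma^{-1}$ is $3$-Lipschitz on nearby points and, for some constant $A$,
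$$
|t(\beta z)|\le0.55|t(z)|,\qquad|\beta z-z|\le A|t(z)|,\qquad|f(z)-z|\le A|t(z)|^2.
$$
For $z$ close to $S_j$, the forward $\beta$-orbit of $z$ thus stays close to $z$. Put $z_{k,i}=\gamma^{i-k}\beta^kz$ for $0\le i\le k$. Since $z_{k+1,i}=\gamma^{i-k}f\beta^kz$, induction gives
$$
|z_{k+1,i}-z_{k,i}|\le A\,3^{k-i}(0.55)^{2k}|t(z)|^2\le A(0.91)^k|t(z)|^2.
$$
In particular, $z_{k,i}$ stays within $12A|t(z)|^2$ of $\beta^iz$, so all these points are defined. The limit $a=\lim\gamma^{-k}\beta^k$ is analytic near $S_j$, with $a-\id=O(t^2)$ and $a\beta=\gamma a$.

We cut off $a-\id$ at distance $\lambda_j$ from $S_j$ and compose with $\pi$. The resulting map $h$ has $C^1$-distance $O(\lambda_j)$ from $\id$ on the $j$-th collar. For small $\lambda_j$ it belongs to $\F$ and respects $S$, and $f_1=(\gamma^{-1}h^{-1}\gamma h)^{-1}f$ still lies in $\mathcal U_S$. Moreover, $f_1=\id$ near $S$. It remains to apply to $f_1$ Lemma \ref{fragmentation}, and then Lemma \ref{eight} with $\gamma$ in place of $g$.
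\end{proof}

\section{Holomorphic functions on tubes of variable width}\label{sect-tubes}
Let $W$ be a complexification of $M$, taken as a closed, conjugation invariant complex submanifold of a neighborhood of $\R^m$ in $\C^m$, with $W\cap\R^m=M$. Near $M$, the map $\pi$ extends to a holomorphic retraction onto $W$, and $P=d\pi$ is a holomorphic field of symmetric projections onto $TW$. A map is called \emph{real} if it commutes with conjugation. Functions on $\R^m$ are regarded as functions of $\re z$ on $\C^m$.

A \emph{gauge} is a smooth function $\ell>0$ on $\R^m$ with $|d\ell|\le1/100$ and $\ell|d^2\ell|\le1$. A statement holds \emph{for small $\ell$} if it holds whenever $\ell$ lies below a suitable positive continuous function. That function may depend on all data chosen before $\ell$. Given a function or constant $\rho$, we set
$$
D(\rho)=\{z\in W:|\im z|<\rho(z)\ell(z)\},\qquad\|u\|_\rho=\sup_{D(\rho)}|u|/\ell.
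$$

For $p\in M$, put $B_p(s)=\{x\in\R^m:|x-p|<s\ell(p)\}$, and let $w_p(z)$ be the orthogonal projection of $(z-p)/\ell(p)$ to $T_pM\otimes\C\cong\C^n$. Fix $s$ and magnify the complex ball of center $p$ and radius $s\ell(p)$ by $1/\ell(p)$. For small $\ell$, uniformly in $p$, the part of $W$ in this ball becomes the graph over $\C^n$ of a real holomorphic map that is as small as we please, and $\pi$ becomes as close as we please to the orthogonal projection. Consequently, Cauchy estimates in the charts $w_p$ hold with constants that depend only on $n$. Also, each $z\in D(1)$ is within $2|\im z|$ of $M$.

Let $I\subset M$ be a maximal set such that the balls $B_p(1/5)$, $p\in I$, are disjoint. The balls $B_p(1/2)$ cover $M$, the balls $B_p(1)$ cover $\re D(1)$, and each $B_p(10)$ meets at most $C$ of the $B_q(10)$. We fix a partition of unity $(\vartheta_p)_{p\in I}$ on $M$, subordinate to the $B_p(1)$, with uniformly bounded derivatives in the charts.

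There is $c_0\in(0,1)$ with the following property: if $\sigma>0$ and $|d\sigma|^2+\sigma|d^2\sigma|\le c_0$ on $\R^m$, then the Levi form of
$$
q_\sigma(x+iy)=|y|^2/\sigma(x)^2
$$
is at least $1/(4\sigma^2)$ on $\{q_\sigma<1\}$. Indeed, the derivatives in $y$ contribute $1/(2\sigma^2)$, and the other terms are $O(\sqrt{c_0}/\sigma^2)$. Put $r_0=\sqrt{c_0/2}$. We call a smooth function $0<\rho\le r_0$ \emph{admissible} if $\sigma=\rho\ell$ satisfies the above inequality. Constants in $(0,r_0]$ are admissible. If $\rho$ is admissible and $\ell$ is small, then $D(\rho)$ is Stein, and it contains the ball in $W$ of radius $\delta\ell(z)/2$ around any $z\in D(\rho-\delta)$.

\begin{lemma}\label{dbar}
Let $\ell$ be small, $\rho$ admissible, and $\psi\in C^\infty(\R^m)$ with $\ell|d\psi|+\ell^2|d^2\psi|\le K$. Let $\alpha$ be a smooth $\db$-closed $(0,1)$-form on $D(\rho)$ with $A^2:=\int|\alpha|^2\ell^2e^{2\psi}<\infty$. Then, $\db v=\alpha$ has a solution, linear in $\alpha$, with $\int|v|^2e^{2\psi}\le C_KA^2$ and
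$$
|v(z)|\le C_K\Big((\delta\ell(z))^{-n}e^{-\psi(z)}A+\ell(z)\sup_{|z'-z|<\ell(z)}|\alpha(z')|\Big),\qquad z\in D(\rho-\delta),\ \delta>0.
$$
\end{lemma}
\begin{proof}
We use the K\"ahler metric induced by $\C^m$. For small $\ell$ its Ricci curvature is at least $-\ell^{-2}$ on $D(r_0)$. Let $\varphi=Lq_{r_0\ell}-2\psi$. For $L=L(n,K)$ large, the sum of the Levi form of $\varphi$ and the Ricci form is at least $\ell^{-2}$. By H\"ormander's $L^2$-estimate on weakly pseudoconvex K\"ahler manifolds \cite[Chap.\ VIII, Sect.\ 6]{Demailly}, the minimal solution in $L^2(e^{-\varphi})$ satisfies $\int|v|^2e^{-\varphi}\le C\int|\alpha|^2\ell^2e^{-\varphi}$. As $0\le q_{r_0\ell}\le1$, this is the first bound. The second follows from the inequality
$$
|v(0)|\le C\big(s^{-n}\|v\|_{L^2}+s\sup|\db v|\big)
$$
on a ball of radius $s$ in $\C^n$ \cite{HW}.
\end{proof}

\begin{lemma}\label{sum}
Let $\ell$ be small and $\rho$ admissible. For $p\in I$, let $\alpha_p$ be a smooth $\db$-closed $(0,1)$-form on $D(\rho)$ that vanishes unless $\re z\in B_p(5)$, with $|\alpha_p|\le A$. Then, $\db v=\sum_p\alpha_p$ has a solution such that $\|v\|_{\rho-\delta}\le C\delta^{-n}A$ for all $\delta>0$. It depends linearly on $(\alpha_p)$, and it tends to $0$ in $L^2_{\rm loc}$ if $A$ is fixed and each $\alpha_p$ tends to $0$ pointwise.
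\end{lemma}
\begin{proof}
Consider the weights
$$
\omega_p(x)=\frac{|x-p|^2+\ell(p)^2}{\ell(x)\ell(p)}.
$$
Since $\ell(x)\le\ell(p)+|x-p|$, Lemma \ref{dbar} applies to $\psi=(m+n+1)\log\omega_p$ with $K=C$. We have $\omega_p\le C$ on $B_p(7)$ and $\ell(p)/\ell(x)\le\omega_p(x)$ everywhere. The solution of $\db v_p=\alpha_p$ therefore satisfies $|v_p|\le C\delta^{-n}A\ell\omega_p^{-m}$ on $D(\rho-\delta)$. The balls $B_p(1/5)$ are disjoint, whence
$$
\sum_{p\in I}\omega_p(x)^{-m}\le C\sum_{p\in I}\frac{\ell(x)^m\ell(p)^m}{(\ell(x)+|x-p|)^{2m}}\le C\int_{\R^m}\frac{\ell(x)^m\,d\xi}{(\ell(x)+|x-\xi|)^{2m}}\le C.
$$
We take $v=\sum v_p$. The last assertion follows by dominated convergence.
\end{proof}

We now derive two approximation results by the method of H\"ormander and Wermer \cite{HW}.

\begin{lemma}\label{fields}
For $\eta>0$ there is $r=r(n,\eta)>0$ such that the following holds for small $\ell$. Let $F$ be a smooth vector field on $M$ whose $C^{n+3}$-norm on $M\cap B_p(2)$, in the chart $w_p$, is at most $A$ for all $p\in I$. Then, there is a real holomorphic vector field $V$ on $D(r)$ with $\|V\|_r\le CA$ and $|V-F|/\ell+|dV-dF|\le\eta A$ on $M$.
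\end{lemma}
\begin{proof}
Extend $\vartheta_pF$ to $\widetilde F_p$ on $D(2r)$ by its Taylor polynomial of order $n+2$ in $i\im w_p$. Then $|\db\widetilde F_p|\le CAr^{n+2}$. Lemma \ref{sum} gives $v$ such that $V_0=\sum\widetilde F_p-v$ is holomorphic and $\|v\|_r\le CAr^2$. On the ball of radius $r\ell(x)/2$ around $x\in M$, the map $V_0$ differs from the complexified first order Taylor polynomial of $F$ at $x$ by at most $CAr^2\ell(x)$. Hence $|dV_0-dF|\le CAr$ at $x$. We take for $V$ the average of $PV_0$ and $z\mapsto\overline{(PV_0)(\bar z)}$, with $r$ small.
\end{proof}

Let $S$ be a wall. Given $\varepsilon_j>0$ with $\sum\varepsilon_j\le1$, the function $\mu_0=\sum\varepsilon_jd_j$ is positive and $1$-Lipschitz. Smoothing it with a partition of unity at its own scale \cite[Thm.\ 1.4.10]{Hormander}, we find a gauge $\mu$ with $c\mu_0\le\mu\le\mu_0$. We call such gauges \emph{adapted} to $S$. Since $\mu_0(x)\le\sum_{R_j>|x|}\varepsilon_j$, there are adapted gauges below every positive continuous function.

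If a smooth diffeomorphism $h$ respects $S$, then each $d_j\circ h$ is comparable to $d_j$, because $S_j$ is a compact regular level set. On a given compact set both equal $1$ for large $j$. Therefore
\begin{equation}\label{invariance}
\Lambda^{-1}\mu\le\mu\circ h\le\Lambda\mu\qquad\text{on }M,
\end{equation}
where $\Lambda$ is a locally bounded function that is \emph{independent of the adapted gauge} $\mu$. This is the reason for introducing walls. Note also that, for small $\mu$, the function $\ell=\mu^2$ is a gauge, and $|d\ell|\le\mu$ is small too.

\begin{proposition}\label{relations}
Let $H$ be a finite set of smooth diffeomorphisms that respect $S$, let $q\in\N$, and let $\varepsilon>0$. Let $\mu$ be a small adapted gauge and $\ell=\mu^2$. Then, there are $h'\in\Diff^\omega(M)$, $h\in H$, such that:
\begin{itemize}
\item[$(i)$] $h^{-1}h'\in\F$, and $h'=h$ if $h$ is analytic.
\item[$(ii)$] If $h_k\cdots h_1=\id$, with $h_i\in H$ and $k\le q$, then $e=h_k'\cdots h_1'$ extends to a real holomorphic map $D(1)\to W$ with $\|e-\id\|_1\le\varepsilon$.
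\end{itemize}
\end{proposition}
\begin{proof}
The letter $\Lambda$ will denote locally bounded functions that do not depend on $\mu$. Extend $h\in H$ to a real smooth map $\widetilde h$ from a neighborhood of $M$ in $W$ into $W$, with $|\db\widetilde h|\le\Lambda|\im z|^{n+3}$. If $h$ is analytic, we take its holomorphic extension and put $h'=\widetilde h$.

Otherwise, we apply Lemma \ref{dbar} to $\alpha=\db\widetilde h$, with the gauge $\mu$, $\rho=r_0$, and $\psi=-(n+3)\log\mu$. For small $\mu$ we have $A\le1$. We obtain a solution $v$, real after averaging, with $|v|\le C\mu^3$ on $T=\{z\in W:|\im z|<r_0\mu/2\}$. The map $h'=\pi\circ(\widetilde h-v)$ is holomorphic on $T$, and $|h'-\widetilde h|\le\Lambda\mu^3$ there. Comparing with the first order Taylor polynomial as in Lemma \ref{fields}, we get $|dh'-dh|\le\Lambda\mu$ on $M$. So $h'$ is as finely close to $h$ as we wish, which proves $(i)$.

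For $(ii)$, take $z\in D(1)$ and $x\in M$ with $|z-x|\le3\mu(x)^2$. Set
$$
x_i=h_i\cdots h_1(x),\qquad z_i=\widetilde h_i\cdots\widetilde h_1(z),\qquad z_i'=h'_i\cdots h'_1(z).
$$
By \eqref{invariance}, $\mu(x_i)/\mu(x)$ lies between $\Lambda(x)^{-1}$ and $\Lambda(x)$. Induction on $i$ now gives
$$
|z_i-x_i|\le\Lambda(x)\mu(x)^2,\qquad|z_i'-z_i|\le\Lambda(x)\mu(x)^3.
$$
For small $\mu$ these bounds imply $z'_i\in T$, so that the induction can continue. The map $\widetilde h_k\cdots\widetilde h_1$ is the identity on $M$ and has a complex linear differential there. Hence $|z_k-z|\le\Lambda(x)\mu(x)^4$. Altogether, $|e(z)-z|\le\Lambda(x)\mu(x)^3\le\varepsilon\ell(z)$ for small $\mu$.
\end{proof}

\section{The Cousin problem with bounds}\label{sect-Cousin}
In this section $\ell$ is a small gauge, and $I'\subseteq I$ is such that the balls $B_p(10)$, $p\in I'$, are disjoint. We fix $\delta>0$ and functions $\rho$, $\rho'\ge\rho$, and $\rho''\ge\rho$ with
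$$
\rho'=\rho\quad\text{on }\bigcup_{p\in I'}B_p(4),\qquad\rho''=\rho\quad\text{outside }\bigcup_{p\in I'}B_p(2).
$$
Thus $D(\rho')\cap D(\rho'')=D(\rho)$ and $D(\rho')\cup D(\rho'')=D(\rho'+\rho''-\rho)$. We assume that $\rho$, $\rho'$, $\rho''$, and $\rho'+\rho''-\rho$ are admissible, and that they remain so after subtracting any constant in $[0,\delta]$. Continuity of operators will always refer to locally uniform convergence on norm bounded sets.

\subsection{Linear case}
\begin{proposition}\label{linear}
There is a continuous linear operator that assigns to each real holomorphic $u:D(\rho)\to\C^m$ of finite norm two real holomorphic maps $u'$ on $D(\rho')$ and $u''$ on $D(\rho'')$ such that
$$
u=u'+u'',\qquad\|u'\|_{\rho'-\delta}+\|u''\|_{\rho''-\delta}\le C\delta^{-n}\|u\|_\rho.
$$
\end{proposition}
\begin{proof}
For $p\in I'$ take $\beta_p\in C_c^\infty(B_p(4))$, equal to $1$ on $B_p(3)$, with $0\le\beta_p\le1$ and $\ell|d\beta_p|\le C$. Put $\beta=\sum\beta_p$. Over $\supp d\beta_p$ all four tubes coincide. Hence $\alpha_p=u\,\db\beta_p$ extends by zero to a closed form on $D(\rho'+\rho''-\rho)$, with $|\alpha_p|\le C\|u\|_\rho$. Let $v$ be given by Lemma \ref{sum}. The maps $u'=\beta u-v$ and $u''=(1-\beta)u+v$ are holomorphic on $D(\rho')$ and $D(\rho'')$, respectively. We make them real by averaging.
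\end{proof}

\subsection{Non-linear case}
We write $E(u)=\pi\circ(\id+u)$. Suppose that $u_1,\dots,u_k$ are holomorphic and $\|u_i\|_\rho\le t\le c_k\delta$. Taylor's formula and the Cauchy estimates show that $E(u_1)\circ\dots\circ E(u_k)$ is defined on $D(\rho-\delta)$ and that
\begin{equation}\label{composition}
\|E(u_1)\circ\dots\circ E(u_k)-\id-P(u_1+\dots+u_k)\|_{\rho-\delta}\le C_kt^2/\delta.
\end{equation}
A map $f$ with values in $W$ satisfies $f=E(f-\id)$.

\begin{lemma}\label{smallmaps}
Let $0<r\le1$. If $f:D(r)\to W$ is real holomorphic and $\|f-\id\|_r\le c_r$, then $f|_M\in\F^\omega$.
\end{lemma}
\begin{proof}
Let $0\le\chi\le1$ and $\ell|d\chi|\le C$. In every chart $w_p$, the map $E(\chi(f-\id))$ of $M$ is $C^1$-close to the identity. It is thus an injective, proper local diffeomorphism, and hence a diffeomorphism of $M$. The sets $M\cap B_p(1)$ split into at most $C$ families of cells, so the proof of Lemma \ref{fragmentation} applies with the partition of unity $(\vartheta_p)$.
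\end{proof}

\begin{proposition}\label{nonlinear}
Let $f:D(\rho)\to W$ be real holomorphic with $t=\|f-\id\|_\rho\le c_\delta$. Then, there are real holomorphic maps $a:D(\rho'-\delta)\to W$ and $b:D(\rho''-\delta)\to W$, depending continuously on $f$, such that
$$
f^{-1}=b\circ a\quad\text{on }M,\qquad\|a-\id\|_{\rho'-\delta}+\|b-\id\|_{\rho''-\delta}\le C_\delta t.
$$
\end{proposition}
\begin{proof}
Put $\delta_k=2^{-k-3}\delta$, $s_k=2(\delta_0+\dots+\delta_{k-1})<\delta/2$, and $f_0=f$. Suppose that $f_k$ is defined on $D(\rho-s_k)$, and let $t_k=\|f_k-\id\|_{\rho-s_k}$. We split $f_k-\id=u_k'+u_k''$ by Proposition \ref{linear}, with $s_k$ subtracted from all three functions and with $\delta_k$ in place of $\delta$. Set
$$
f_{k+1}=E(-u_k')\circ f_k\circ E(-u_k'').
$$
By \eqref{composition}, $t_{k+1}\le C\delta_k^{-2n-1}t_k^2$ as long as $t_k\le c\delta_k^{n+1}$. For $c_\delta$ small, it follows by induction that $t_k\le2^{-(2n+1)k}t$ for all $k$.

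The norms of $u_k'$ on $D(\rho'-\delta/2)$ and of $u_k''$ on $D(\rho''-\delta/2)$ are thus at most $C_\delta2^{-k}t$. So the maps
$$
a_k=E(-u_k')\circ\dots\circ E(-u_0'),\qquad b_k=E(-u_0'')\circ\dots\circ E(-u_k'')
$$
are defined, and within $C_\delta t$ of $\id$, on $D(\rho'-3\delta/4)$ and $D(\rho''-3\delta/4)$. By the Cauchy estimates, consecutive terms differ by at most $C_\delta2^{-k}t$ on $D(\rho'-\delta)$ and $D(\rho''-\delta)$. The convergence is uniform in $f$, so the limits $a$ and $b$ depend continuously on $f$. On $M$ we have $a_kfb_k=f_{k+1}$, whence $afb=\id$.
\end{proof}

\section{Normal subgroups and commutator length}\label{sect-normal}
\subsection{Products of conjugates}
Here is our main result. Recall that $M$ is an arbitrary connected real analytic $n$-manifold.

\begin{theorem}\label{main}
There is a constant $C(n)$ such that, for every $g\in\Diff^\omega(M)\setminus\{\id\}$ and every $f\in\F^\omega$,
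$$
|f|_g\le8\frag(f)+C(n).
$$
\end{theorem}

The proof requires two more results. In both of them $S$ is a wall, $\gamma_0,\dots,\gamma_m$ are as in Proposition \ref{gammas}, $\mu$ is a small adapted gauge, and $\ell=\mu^2$. By the \emph{model fields} on $\R^n$ we mean $\partial_i$, $w_k\partial_i$, and $-\sum_iw_i\partial_i$.

\begin{lemma}\label{curves}
There is a partition $I=I_1\cup\dots\cup I_J$, with $J=J(n)$ even and empty parts allowed, such that the balls $B_p(10)$, $p\in I_j$, are disjoint for each $j$ and the following holds. For $\eta>0$ there are $r_1,C_1>0$, depending only on $n$ and $\eta$, such that for each $j$ and each model field $A$ there are a real holomorphic vector field $Z$ on $D(r_1)$ and maps $\psi_s\in\F^\omega$, $0<s<1/C_1$, with:
\begin{itemize}
\item[$(i)$] $|\psi_s|_g\le C$.
\item[$(ii)$] $\|Z\|_{r_1}\le C_1$, and $\psi_s^{\pm1}$ extend holomorphically with $\|\psi_s^{\pm1}-\id\mp sZ\|_{r_1}\le C_1s^2$.
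\item[$(iii)$] For $p\in I_j$, the $C^1$-distance from $Z$ to $A$ on $M\cap B_p(8)$, in the chart $w_p$, is at most $\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Call $\gamma\in\F^\omega$ \emph{controlled} if $\ell\circ\gamma^{\pm1}\le C\ell$ on $M$ and $\gamma^{\pm1}$ extend holomorphically to $D(c)$ with differentials bounded by $C$. Such maps send $D(r)$ into $D(Cr)$ for small $r$, so a product of a bounded number of them is controlled. The $\gamma_i$ are controlled, by Proposition \ref{gammas}$(i)$.

STEP $1$: There is a set $\Gamma$ of at most $2m+2$ controlled maps with $|\gamma|_g\le C$ such that, for each $x\in M$, some $\gamma\in\Gamma$ moves $M\cap B_x(10)$ off itself.

If $\dist(x,S)\ge400\ell(x)$, then $|\gamma_i(x)-x|\ge100\ell(x)$ for some $i$, by Proposition \ref{gammas}$(iii)$. As $\|d\gamma_i\|<5/2$, this $\gamma_i$ even moves $M\cap B_x(20)$ off itself.

For the other points, let $\nu$ be the unit gradient field of $|x|$ near $S$. Put $F=\sum\vartheta_p\ell(p)\nu$, where the sum is over the $p\in I$ with $\dist(p,S)\le3000\ell(p)$. Lemma \ref{fields} gives $V$ with $\|V\|_c\le C$ and $|V-F|\le10^{-4}\ell$ on $M$. Its time $1000$ map $\tau$ is a product of a bounded number of maps as in Lemma \ref{smallmaps}, so it is controlled. Let $\dist(x,S)<400\ell(x)$. Since $\ell$ and $|d\ell|$ are small, $S$ is almost a hyperplane in the chart $w_x$, and on $M\cap B_x(10)$ the map $\tau$ differs by less than $1$ from the normal translation by $1000$. Thus $x'=\tau(x)$ satisfies $\dist(x',S)\ge400\ell(x')$ and $\tau(M\cap B_x(10))\subset B_{x'}(20)$. We let $\Gamma$ consist of the $\gamma_i$ and the $\tau^{-1}\gamma_i\tau$.

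STEP $2$: Join distinct $p,q\in I$ if $\gamma^{\pm1}(M\cap B_p(10))$ meets $B_q(10)$ for some $\gamma\in\Gamma\cup\{\id\}$. The maps in $\Gamma$ are controlled, so this graph has degree at most $C$. Color it with a bounded number of colors, and subdivide the colors according to a choice of $\gamma\in\Gamma$ that displaces $M\cap B_p(10)$. This defines the $I_j$. For each $j$, one $\gamma\in\Gamma$ moves the whole set $O_j=M\cap\bigcup_{p\in I_j}B_p(10)$ off itself.

Let $F$ be the field supported in $O_j$ that is given in each chart $w_p$, $p\in I_j$, by a fixed cut-off of $A$, equal to $A$ on $\{|w|\le9\}$. Approximate it by $V$ as in Lemma \ref{fields}, and put
$$
Z=V-\gamma_*V,\qquad\psi_s=[\exp(sV),\gamma]=\exp(sV)\circ\exp(-s\gamma_*V).
$$
Then $|\psi_s|_g\le2|\gamma|_g$. Since $\gamma$ is controlled, $V$ and $\gamma_*V$ are bounded on a common tube, which gives $(ii)$. On $O_j$ we have $\gamma_*F=0$, and so $Z-F=(V-F)-\gamma_*(V-F)$ there. This gives $(iii)$.
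\end{proof}

\begin{proposition}\label{perturbative}
There is $\varepsilon_0=\varepsilon_0(n)>0$ such that, for small adapted $\mu$, every real holomorphic $e:D(1)\to W$ with $\|e-\id\|_1\le\varepsilon_0$ satisfies $|e|_g\le C$.
\end{proposition}
\begin{proof}
We choose small numbers $\eta,s_0,r,\varepsilon,s,t$ in this order. All of them depend only on $n$, and $\mu$ is taken small afterwards. The maps near the identity that occur below belong to $\F^\omega$ by Lemma \ref{smallmaps}. We write $f\sim f'$ if $|f^{-1}f'|_g\le C$. This relation is compatible with products and inverses, and we use it a bounded number of times.

STEP $1$: Enlarging the tube. Let $\varphi_j$ be the map $\psi_{s_0}$ that Lemma \ref{curves} associates with $I_j$ and $-\sum w_i\partial_i$. Let $\eta$, $s_0$, and $r\le r_1/8$ be small. By the Cauchy estimates, in the charts we have $\|d\varphi_j\|\le5/4$ on $D(3r)$, and $\|d\varphi_j\|\le1-3s_0/4$ on the part of $D(3r)$ over $B_p(7)$, $p\in I_j$. Also, $\|\varphi_j-\id\|_{3r}\le1/2$.

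In each chart, the height $\mathbf h(z)=|\im z|/\ell(z)$ equals $|\im w_p(z)|$ up to a factor as close to $1$ as we wish, because $\ell$ and $|d\ell|$ are small. Since $\varphi_j$ is real, we obtain, for $z\in D(2r)$,
\begin{equation}\label{height}
\mathbf h(\varphi_j(z))\le
\begin{cases}
(1-s_0/2)\,\mathbf h(z)&\text{if }\re\varphi_j(z)\in\bigcup_{p\in I_j}B_p(5),\\
\tfrac32\,\mathbf h(z)&\text{otherwise.}
\end{cases}
\end{equation}

Using fixed bump functions of $|x-p|/\ell(p)$, define $\chi_j,\zeta_j:\R^m\to[0,1]$ as follows, where the unions are over $p\in I_j$. The function $\chi_j$ equals $1$ on $\bigcup B_p(1)$ and $0$ outside $\bigcup B_p(2)$. The function $\zeta_j$ equals $0$ on $\bigcup B_p(4)$ and $1$ outside $\bigcup B_p(5)$. For small $\varepsilon<1/J$, \eqref{height} implies
\begin{equation}\label{inclusion}
\varphi_j\big(D(r(1+J\varepsilon))\big)\subset D(r(1-\varepsilon+\zeta_j)).
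\end{equation}
Put $\delta=\varepsilon r/(4J)$ and $\rho_j=r+\varepsilon r(\chi_1+\dots+\chi_j)-2j\delta$, so that $\rho_0=r$.

Let $f_0:D(r)\to W$ be real holomorphic with $\|f_0-\id\|_r\le2t$. We construct $f_j:D(\rho_j)\to W$ with $\|f_j-\id\|_{\rho_j}\le Ct$. Given $f_{j-1}$, apply Proposition \ref{nonlinear} with
$$
I'=I_j,\qquad\rho=\rho_{j-1},\qquad\rho'=\rho+r\zeta_j,\qquad\rho''=\rho+\varepsilon r\chi_j.
$$
The functions that must be admissible have the form $r\sigma$, with $1/2\le\sigma\le3$ and $\ell|d\sigma|+\ell^2|d^2\sigma|$ bounded independently of $r$ and $\varepsilon$. They are therefore admissible if $r$ was chosen small. We get $f_{j-1}^{-1}=ba$, where $a$ is holomorphic on $D(r(1-\varepsilon+\zeta_j))$ and $b$ on $D(\rho_j+\delta)$. By \eqref{inclusion}, $\varphi_j^{-1}a\varphi_j$ is holomorphic and within $Ct$ of $\id$ on $D(r(1+J\varepsilon))\supset D(\rho_j)$. Hence
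$$
f_j=b\circ\varphi_j^{-1}\circ a\circ\varphi_j
$$
has the required properties, and $f_j\sim f_{j-1}^{-1}$ because $|\varphi_j|_g\le C$. Now $J$ is even and $\sum\chi_j\ge1$ on $\re D(1)$. So we have constructed, continuously in $f_0$, a map $f_J$ with
\begin{equation}\label{larger}
f_J\sim f_0,\qquad\|f_J-\id\|_{r(1+\varepsilon/2)}\le Ct.
\end{equation}

STEP $2$: Writing vector fields as sums of brackets. Let $Z_1,\dots,Z_N$, $N=J(n+n^2)$, be the fields that Lemma \ref{curves} associates with all the $I_j$ and the models $\partial_i$ and $w_k\partial_i$. Consider the holomorphic bundle map
$$
L:\C^N\to TW\oplus\operatorname{End}(TW),\qquad L(a)=\Big(\sum a_kZ_k,\ \sum a_kP\,dZ_k\Big).
$$
Define $(a_k)=L^{\mathsf T}(LL^{\mathsf T})^{-1}(0,\operatorname{Id})$, with transposes taken for the standard complex bilinear forms. This expression does not change if the first component of $L$ is divided by a constant. Over $B_p(1)$ we divide it by $\ell(p)$. Then $L$ is bounded, and at real points it is uniformly surjective by Lemma \ref{curves}$(iii)$, as $\eta$ is small. By the Cauchy estimates, $LL^{\mathsf T}$ has a uniformly bounded inverse on $D(2r)$ if $r$ was chosen small. So the $a_k$ are real holomorphic functions on $D(2r)$, bounded by $C$, with
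$$
\sum a_kZ_k=0,\qquad\sum a_kP\,dZ_k=\operatorname{Id}.
$$
Differentiating the first identity shows that $\sum a_kdZ_k(v)=-\sum da_k(v)Z_k$ is tangent to $W$ for $v\in TW$. By the second identity it equals $v$. Taking traces gives $\sum da_k(Z_k)=-n$. With the bracket $[Z,Y]=dY(Z)-dZ(Y)$, we conclude that
\begin{equation}\label{brackets}
\sum_k[Z_k,a_kX]=-(n+1)X
\end{equation}
for every holomorphic vector field $X$.

STEP $3$: Reducing the norm. Let $\psi_{k,s}$ be the maps associated with $Z_k$. Put
$$
X=P(f_J-\id),\qquad Y_k=\frac{a_kX}{(n+1)s},\qquad b_k=\psi_{k,s}^{-1}\circ\exp(Y_k)\circ\psi_{k,s}\circ\exp(-Y_k).
$$
Then $|b_k|_g\le C$. In what follows, the implied constants do not depend on $s$ or $t$. If $s$ and $t/s$ are small, then in the norm of $D(r(1+\varepsilon/3))$ we have
$$
b_k-\id=\psi_{k,s}^*Y_k-Y_k+O(t^2/s^2)=s[Z_k,Y_k]+O(st+t^2/s^2).
$$
By \eqref{composition}, \eqref{larger}, and \eqref{brackets}, the map $\Phi(f_0)=b_1\circ\dots\circ b_N\circ f_J$ equals $\id+O(st+t^2/s^2)$ on $D(r)$. Choosing first $s$ and then $t$ small, we obtain a continuous operator $\Phi$ with
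$$
\Phi(f_0)\sim f_0,\qquad\|\Phi(f_0)-\id\|_r\le t/3.
$$

STEP $4$: The fixed point. Take $\varepsilon_0=t/3$. Let $\mathcal B$ be the set of real holomorphic $u:D(r)\to\C^m$ with $\|u\|_r\le t$. It is convex, and it is compact for locally uniform convergence by Montel's theorem. The map
$$
u\mapsto e\circ\Phi(E(u))-\id
$$
is continuous and sends $\mathcal B$ into itself. By the Schauder--Tychonoff theorem it has a fixed point $u$. Then $\id+u$ takes values in $W$, so that $f_0=E(u)=\id+u$ satisfies $f_0=e\circ\Phi(f_0)$. Since $\Phi(f_0)\sim f_0$, we get $|e|_g\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
STEP $1$: $f\in\mathcal U_S$ and $f-\id=O(\theta^2)$ along a wall $S$. By Proposition \ref{smoothword},
$$
f=\prod_{i=1}^qh_i\gamma_0^{\pm1}k_i,\qquad k_i=h_i^{-1}\in\F,\quad q\le8n+10,
$$
and all these maps respect $S$. Apply Proposition \ref{relations} to $H=\{f^{-1},\gamma_0^{\pm1},h_i,k_i\}$, to relations of length at most $3q+1$, and to $\varepsilon=\varepsilon_0$. As $\varepsilon_0$ does not depend on the gauge, we can take $\mu$ small enough for Proposition \ref{perturbative} as well. We find that
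$$
e=f^{-1}\prod_{i=1}^qh_i'\gamma_0^{\pm1}k_i'\qquad\text{and}\qquad e_i=h_i'k_i'
$$
satisfy $|e|_g,|e_i|_g\le C$. Since $h'_i\in\F^\omega$ and $h_i'\gamma_0^{\pm1}k_i'=(h_i'\gamma_0^{\pm1}h_i'^{-1})e_i$, it follows that $|f|_g\le C$.

STEP $2$: $f$ is close to $\id$. Fix disjoint walls $S$ and $S'$, and a smooth function $\chi$ equal to $0$ near $S$ and to $1$ near $S'$. Apply Lemma \ref{relative} to $\pi\circ(\id+\chi(f-\id))$ and $\Sigma=S\cup S'$. We get an analytic $f_1$ that agrees to first order with $\id$ along $S$ and with $f$ along $S'$. If $f$ is close enough to $\id$, we can arrange that $f_1\in\mathcal U_S$ and $f_1^{-1}f\in\mathcal U_{S'}$. The first step applies to both, so $|f|_g\le C$.

STEP $3$: $f$ is arbitrary. By \eqref{density}, there is $f'\in\F^\omega$ with $|f'|_g\le8\frag(f)$ such that $f'^{-1}f$ is covered by the second step.
\end{proof}

\subsection{Consequences}
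\begin{corollary}\label{normal}
Let $G$ be $\Diff^\infty(M)$ or $\Diff^\infty(M)_0$, and put $G^\omega=G\cap\Diff^\omega(M)$. The group $\F^\omega$ is simple and is contained in every non-trivial normal subgroup of $G^\omega$. The map $N\mapsto N\cap G^\omega$ is a bijection from the finely open normal subgroups of $G$ onto the non-trivial normal subgroups of $G^\omega$.
\end{corollary}
\begin{proof}
The assertions on $\F^\omega$ follow from Theorem \ref{main}. An open normal subgroup of $G$ contains a non-trivial analytic element, and so it contains $\F$ by Lemma \ref{eight}. Conversely, any subgroup containing $\F$ is open. Finally, $G^\omega/\F^\omega\cong G/\F$, because $G^\omega$ is dense and $\F$ is open.
\end{proof}

A group is \emph{uniformly simple} if there is $k$ such that, for every non-trivial $g$, each element is a product of at most $k$ conjugates of $g^{\pm1}$.

\begin{corollary}\label{simple}
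If $M$ is diffeomorphic to the interior of a compact manifold with possibly empty boundary, then $\Diff^\omega(M)_0$ is simple. It is uniformly simple if $M$ is $\R^n$, a sphere, or a closed manifold of dimension different from $2$ and $4$.
\end{corollary}
\begin{proof}
We must show that $\F=\Diff^\infty(M)_0$, and that $\frag$ is bounded in the listed cases. For closed $M$, the equality follows from Lemma \ref{fragmentation}. Boundedness follows from the uniform simplicity of $\Diff^\infty(M)_0$ for spheres and for $n\ne2,4$ \cite{Ts09,Ts12}, applied to an elementary $g$.

Now let $M$ be open, with collar $Q\times(0,\infty)$ at infinity, where $Q$ is closed. Let $(f_s)$ be an isotopy from $\id$ to $f$. Choose inductively $b_1<a_1<b_2<a_2<\cdots$, tending to infinity, such that $f_s(Q\times\{a_j\})\subset Q\times(b_j,b_{j+1})$ for all $s$. Cutting off the generating vector field, we find an isotopy $f_s'$ that is compactly supported in each $Q\times(b_j,b_{j+1})$, trivial elsewhere, and equal to $f_s$ near each $Q\times\{a_j\}$. Then $f_s'^{-1}f_s$ consists of compactly supported isotopies of the sets $Q\times(a_j,a_{j+1})$ and of the part $M_1$ of $M$ below $a_1$.

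For each component $Q_0$ of $Q$, the manifold $Q_0\times\R$ is portable in the sense of \cite{BIP}. It is proved there that every conjugation invariant norm on $\Diff_c^\infty(Q_0\times\R)_0$ is then bounded. So each element of this group is a product of a bounded number of diffeomorphisms that are isotopic to the identity inside a ball. Carrying out these factorizations in all slabs simultaneously, we see that $f$ is the product of an element of $\Diff_c^\infty(M_1)_0\subset\F$ and a bounded number of elementary diffeomorphisms. For $M=\R^n$ we can take $M_1$ to be a ball, so that $\frag$ is bounded.
\end{proof}

We write $\cl^\infty$ and $\cl^\omega$ for the commutator lengths in $\Diff^\infty(M)_0$ and $\Diff^\omega(M)_0$, with the value $\infty$ outside the commutator subgroups. A group is \emph{uniformly perfect} if its commutator length is bounded.

\begin{corollary}\label{commutators}
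For every connected $M$ and every $f\in\Diff^\omega(M)_0$,
$$
\cl^\infty(f)\le\cl^\omega(f)\le\cl^\infty(f)+C.
$$
The inclusion $\Diff^\omega(M)_0\to\Diff^\infty(M)_0$ induces an isomorphism of abelianizations and preserves stable commutator length. One of these groups is uniformly perfect if and only if the other one is.
\end{corollary}
\begin{proof}
Take for $g$ a non-trivial commutator in $\F^\omega$. By Theorem \ref{main} and Lemma \ref{fragmentation}, $\cl^\omega\le C$ on the analytic elements of a neighborhood of $\id$. Given $f=\prod_{i=1}^k[a_i,b_i]$ with smooth entries, we approximate the entries by analytic ones so well that the error lies in this neighborhood. This proves the inequality. The other assertions follow from it, since $\Diff^\omega(M)_0$ is dense and $\cl^\infty\le2(n+1)$ near $\id$.
\end{proof}

\begin{remark}
Fukui, Rybicki, and Yagasaki \cite{FRY} proved that $\cl^\infty\le8$ on every open manifold of odd dimension. Hence $\Diff^\omega(M)_0$ is uniformly perfect for all these manifolds, including those of infinite topological type. By Corollary \ref{normal}, $\Diff^\omega(M)_0$ is simple if and only if $\F=\Diff^\infty(M)_0$. For manifolds not covered by Corollary \ref{simple} this is a question about smooth diffeomorphisms only, and we do not decide it here.
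\end{remark}

\end{document}
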